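\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\def\R{\mathbb R}
\def\V{\mathcal V}
\def\e{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\newtheorem*{conj}{Conjecture}
\newtheorem*{quest}{Question}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Nonexistence and Uniqueness for Complete Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every noncompact manifold of dimension at least three, each complete metric is conformal to a complete metric from which no complete Ricci flow starts. In dimension at least four there are such metrics with positive Ricci curvature. The proof requires Perelman's pseudolocality theorem for complete flows with no curvature bound, which we establish. It also follows that the only complete Ricci flow starting at Euclidean space is the static one, which answers a question of B.-L. Chen.
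\end{abstract}

\maketitle

\section{Introduction}

A basic problem about the Ricci flow $\partial_tg=-2\Ric$ is to decide which metrics can serve as initial data, and whether the initial data determine the flow. Hamilton \cite{hamilton} solved it for closed manifolds. On a noncompact manifold the natural solutions are the {\em complete Ricci flows}, by which we mean smooth solutions on $M\times[0,T]$, $T>0$, such that every $g(t)$ is complete. No bound on the curvature is part of this definition.

If the initial metric is complete and has bounded curvature, Shi \cite{shi} constructed a complete flow with bounded curvature, and Chen and Zhu \cite{chenzhu} showed that there is only one such flow. On surfaces, existence and uniqueness hold with no curvature assumption, by work of Giesen and Topping \cite{gt,topping2d}. In higher dimensions existence is known under various lower bounds, for instance nonnegative complex sectional curvature \cite{crw}, or a lower Ricci bound together with noncollapsing in dimension three \cite{st}. It is conjectured that $\Ric\geq0$ suffices in dimension three.

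Some hypothesis has long been expected to be necessary; see the surveys \cite{icm,pic1}. The usual candidate is $S^2\times\R$ with a sequence of thinner and thinner necks. Each neck ought to pinch in a time comparable to the square of its radius, and this suggests the following folklore statement.

\begin{conj}
For $n\geq3$ there is a complete Riemannian $n$-manifold which is not the initial condition of any complete Ricci flow.
\end{conj}

Neckpinches have been constructed under symmetry assumptions \cite{simon,ak}, but as far as I know the conjecture has remained open. The difficulty is that one has to exclude {\em all} complete flows, including those whose curvature grows so wildly that it might come in from infinity and reopen the necks. The tool that should prevent this is Perelman's pseudolocality theorem \cite{perelman}. It was extended to complete flows with bounded curvature by Chau, Tam and Yu \cite{cty}, and refined by Lu \cite{lu} and B. Wang \cite{wangA,wangB}, but these versions all assume bounded curvature.

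The same obstacle lies behind a second problem. B.-L. Chen \cite{chen} proved that a complete three-manifold with bounded nonnegative sectional curvature has only one complete Ricci flow, and he asked:

\begin{quest}
For $n\geq4$, is the static flow the only complete Ricci flow starting at Euclidean $\R^n$?
\end{quest}

Cheng and Zhang \cite{cz} gave a positive answer, and a pseudolocality theorem, for flows which satisfy an additional condition called $\mathcal L$-completeness.

We prove the conjecture and answer the question.

\begin{thma}
Let $(M,g)$ be a complete noncompact manifold of dimension $n\geq3$. There is a smooth metric $\hat g$ conformal to $g$, with $C(n)^{-1}g\leq\hat g\leq C(n)g$, which is not the initial condition of any complete Ricci flow.
\end{thma}

\begin{thmb}
For every $n\geq4$ there is a complete metric with $\Ric>0$ on $\R^2\times S^{n-2}$ which is not the initial condition of any complete Ricci flow.
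\end{thmb}

\begin{thmc}
Let $(M,g_0)$ be a complete manifold of any dimension, with bounded curvature and $\inf_x\vol B(x,1)>0$. Every complete Ricci flow starting at $g_0$ coincides with the bounded curvature flow for as long as both are defined. In particular, every complete Ricci flow starting at Euclidean $\R^n$ is static.
\end{thmc}

\begin{rmk}
\begin{enumerate}
\item[1)] The plan for Theorems A and B comes from Neves \cite{neves}, who found finite time singularities of Lagrangian mean curvature flow in every Hamiltonian isotopy class of embedded Lagrangians in a Calabi--Yau surface (see \cite{sz} for a recent development). He grafts a small symmetric model into the given surface and assumes that the flow stays smooth. A local regularity theorem controls the flow on both sides of the place where the model degenerates, and a topological comparison between the two sides gives a contradiction. Such an argument needs neither symmetry nor uniqueness of the actual flow, which is what makes it usable here.
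\item[2)] The local regularity theorem we need is pseudolocality for arbitrary complete flows, Theorem \ref{pseudo}. It rests on a local form of entropy monotonicity, Theorem \ref{mono}, which is the main analytic novelty of the paper.
\item[3)] The metric $\hat g$ differs from $g$ only on a divergent sequence of small balls. The conclusion of Theorem A persists on a neighborhood of $\hat g$ in the Whitney $C^2$ topology.
\item[4)] Theorem A is false for $n=2$ by \cite{gt}. Theorem B shows that the three dimensional existence conjecture for $\Ric\geq0$ has no analogue in any higher dimension. We do not address that conjecture itself, nor uniqueness for collapsed initial data.
\end{enumerate}
\end{rmk}

\section{Preliminaries and sketch of proof}

\subsection{Preliminaries}
The manifold $M$ is connected and has no boundary. We write $d_t$ and $B_t$ for the distance and the balls of $g(t)$, and $R$ for the scalar curvature. The norm $|\Rm|$ bounds all sectional curvatures, and integrals at time $t$ use the volume form of $g(t)$. Set
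$$\Box=\partial_t-\Delta,\qquad \Box^*=-\partial_t-\Delta+R.$$
Along a Ricci flow, $\frac d{dt}\int ab=\int (b\,\Box a-a\,\Box^*b)$ if $a$ has compact support, and
\begin{equation}\label{bochner}
\Box|\nabla a|^2=-2|\nabla^2a|^2+2\langle\nabla a,\nabla\Box a\rangle,\qquad \Box R\geq\tfrac2nR^2.
\end{equation}

For $\tau>0$ let $c_\tau=n+\frac n2\log(4\pi\tau)$. The local entropy of an open set $D$ is
$$\mu(D,g,\tau)=\inf\int \tau(4|\nabla\psi|^2+R\psi^2)-\psi^2\log\psi^2-c_\tau\psi^2,$$
the infimum being over $\psi\in C_c^\infty(D)$ with $\int\psi^2=1$. It does not increase when $D$ is enlarged, it is finite when $D$ is nonempty and relatively compact, and it is unchanged when $g$ and $\tau$ are multiplied by the same constant. For a positive function $u$, Perelman's entropy density is
$$\V(u)=\tau\left(-2\Delta u+\frac{|\nabla u|^2}u+Ru\right)-u\log u-c_\tau u.$$

We need his evolution equation in the presence of a potential.

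\begin{lemm}\label{identity}
Let $\tau'(t)=-1$, let $V$ be smooth, and let $u>0$ solve $(\Box^*+V)u=0$. Then $v=\V(u)$ satisfies
$$(\Box^*+V)v=-2\tau\left|\Ric-\nabla^2\log u-\frac g{2\tau}\right|^2u+2\tau\,\mathrm{div}(u\nabla V)+Vu.$$
\end{lemm}
\begin{proof}
For $V=0$ this is the pointwise computation \cite[Proposition 9.1]{perelman}. In general $\partial_tu$ has the extra term $Vu$, and so $\partial_tv$ has the extra term
\begin{align*}
\frac d{ds}\Big|_{s=0}\V(u+sVu)&=Vv+\tau\bigl(-2u\Delta V-4\langle\nabla V,\nabla u\rangle+2\langle\nabla V,\nabla u\rangle\bigr)-Vu\\
&=Vv-2\tau\,\mathrm{div}(u\nabla V)-Vu.
\end{align*}
This term enters $\Box^*v$ with a minus sign.
\end{proof}

The next computation is also Perelman's \cite[Section 10]{perelman}.

\begin{lemm}\label{localize}
Let $u>0$ be smooth on $D$ with $\int_Du\leq U$. Let $0\neq\eta\in C_c^\infty(D)$ and $m=\int\eta^2u$. Then
$$\int\eta^2\,\V(u)\geq m\,\mu(D,g,\tau)-m\log U-4\tau\int|\nabla\eta|^2u.$$
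\end{lemm}
\begin{proof}
Put $\psi=\eta\sqrt u$. After an integration by parts the left-hand side equals
$$\int\bigl(\tau(4|\nabla\psi|^2+R\psi^2)-\psi^2\log\psi^2-c_\tau\psi^2\bigr)+\int u\,\eta^2\log\eta^2-4\tau\int|\nabla\eta|^2u.$$
The first integral is at least $m\mu(D,g,\tau)-m\log m$. The second is at least $m\log(m/U)$ by Jensen's inequality.
\end{proof}

\subsubsection{Definition of $\e$-cutoff}
An {\em $\e$-cutoff} for a Ricci flow on $M\times[0,T]$ is a compactly supported Lipschitz function $\sigma:M\times[0,T]\to[0,1]$ with
$$|\nabla\sigma|\leq\e\quad\mbox{and}\quad\Box\sigma\leq\e^2.$$
Differential inequalities for Lipschitz functions are understood weakly. Thus the last one means that $\int\phi\,\partial_t\sigma+\langle\nabla\sigma,\nabla\phi\rangle\leq\e^2\int\phi$ for almost all $t$ and all Lipschitz $\phi\geq0$ with compact support. The following standard lemma is proved in the Appendix.

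\begin{lemm}\label{cutoff}
Let $g(t)$, $0\leq t\leq T$, be a complete Ricci flow and $x_0\in M$.
\begin{itemize}
\item[i)] The sets $\{(x,t)\,|\,d_t(x_0,x)\leq A\}$ are compact.
\item[ii)] Suppose $|\Rm|\leq1/t$ on $B_t(x_0,\sqrt t)$ for $0<t<T$, and let $A\geq5n\sqrt T$. There is a $(4/A)$-cutoff which, for every $t$, equals $1$ on $B_t(x_0,A)$ and vanishes outside $B_t(x_0,3A)$.
\item[iii)] For every compact $K\subset M$ and every $\e>0$ there is an $\e$-cutoff equal to $1$ on $K\times[0,T]$.
\end{itemize}
\end{lemm}

\subsubsection{Definition of neck}
Let $n\geq3$ and $\ell=13\sqrt n$. Let $A_0=A_0(n)$ be the large constant fixed in \eqref{A0}, and let $\omega_n$ be the volume of the Euclidean unit ball. A {\em neck of scale $1$} in $(M,g)$ consists of a compact connected smooth domain $N$, a splitting of $\partial N$ into nonempty parts $\partial_-N$ and $\partial_+N$, and a smooth function $\xi_0:M\to[-\ell,\ell]$ with $|\nabla\xi_0|\leq1$, such that
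\begin{itemize}
\item[(N1)] $R\geq-1/8$ on $N$, and $R\geq5n$ on $N\cap\{|\xi_0|<\ell\}$;
\item[(N2)] for every $y\in\partial_\pm N$ we have $\xi_0=\pm\ell$ and $|\Rm|\leq A_0^{-2}$ on $B(y,A_0)$, and $\vol B(y,A_0)\geq\frac12\omega_nA_0^n$.
\end{itemize}
A {\em neck of scale $\lambda$} is a neck of scale $1$ for $\lambda^{-2}g$. In words, a neck is a band of large scalar curvature lying between two thick regions. It need not resemble a cylinder.

\subsection{Sketch of proof}
To prove Theorem A we graft into $(M,g)$ necks of scales $\lambda_j\to0$. It then suffices to show that a neck of scale $1$ is incompatible with a complete flow on $[0,1]$.

\medskip
\noindent{\bf First step:} Perelman proves monotonicity of the entropy with a solution of $\Box^*u=0$ on all of $M$. Without a curvature bound one cannot integrate by parts at infinity. Multiplying by a cutoff $\sigma$ does not help, because nothing controls the term $\int\V(u)\Box\sigma$.

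We confine $u$ instead with a potential $V\approx\e^2\sigma^{-2}$, and pair $\V(u)$ with a solution of the adjoint equation. By Lemma \ref{identity} the resulting errors are {\em linear} in $u$ and involve only $V$ and $\nabla V$. They contain neither the curvature nor $\partial_tV$. They are small because $\sigma^{-4}$ is a supersolution for $\Box+V$.

\medskip
\noindent{\bf Second step:} With the first step available, Perelman's blow-up argument gives pseudolocality for every complete flow. Hence the flow stays almost flat near $\partial_-N$ and near $\partial_+N$.

\medskip
\noindent{\bf Third step:} We have no description of the flow in between. We evolve $\xi_0$ by the heat equation and show that the solution $\xi$ satisfies
$$R\geq\frac{5n}{1-t+\xi^2}-\frac12\quad\mbox{on }N.$$
A flow with surgery can survive this inequality by cutting the neck, so that $\xi$ jumps over the value $0$. A smooth flow cannot, because $N$ is connected and $\xi$ has opposite signs on $\partial_\pm N$. Here $\xi$ plays the role that the Lagrangian angle has in \cite{neves}.

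\subsection{Organization}
The three steps occupy Sections \ref{first}, \ref{second} and \ref{third}. Theorems A, B and C are proved in Section \ref{last}. The Appendix proves three auxiliary lemmas.

\section{First Step: Entropy}\label{first}

\subsection{Setup of Section \ref{first}}
Let $g(t)$, $0\leq t\leq T$, be a smooth Ricci flow, not necessarily complete, and let $\sigma$ be an $\e$-cutoff. Let $D$ be a nonempty connected open set on which $\sigma(\cdot,T)=1$, and let $D_0=\{\sigma(\cdot,0)>0\}$. Fix $\tau_0>0$ and set $\bar\tau=\tau_0+T$.

\subsection{Main result}
\begin{thm}\label{mono}
There are universal constants $c_0,C_0>0$ such that if $\e^2\bar\tau\leq c_0$, then
$$\mu(D,g(T),\tau_0)\geq\mu(D_0,g(0),\bar\tau)-C_0\,\e^2\bar\tau.$$
\end{thm}

\begin{rmk}
{\bf (1)} An inequality of this form was proved by B. Wang \cite{wangA} for flows with bounded curvature. We follow him in starting from a minimizer of the local entropy. The point of Theorem \ref{mono} is that nothing is assumed outside the support of $\sigma$.

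{\bf (2)} Together with Lemma \ref{cutoff} iii), the theorem gives $\mu(M,g(T),\tau_0)\geq\mu(M,g(0),\tau_0+T)$ for every complete Ricci flow.
\end{rmk}

\subsection{Proof of Theorem \ref{mono}}
Write $\mu_T$ and $\mu_0$ for the two entropies, and let $\tau=\bar\tau-t$. The letter $C$ denotes universal constants, and we take $c_0\leq1$.

Fix $\beta>0$. By Lemma \ref{test} there is $\varphi\in C_c^\infty(D)$ such that, at time $T$,
\begin{equation}\label{phi}
\int\varphi^2=1,\qquad\int|\V(\varphi^2)-\mu_T\varphi^2|\leq\beta.
\end{equation}
Smoothing a function of $\sigma(\cdot,0)$, we find $\eta\in C_c^\infty(D_0)$ with $0\leq\eta\leq1$, $|\nabla\eta|\leq8\e$, and $\eta=1$ where $\sigma(\cdot,0)\geq1/2$.

Choose a compact set $K$ whose interior contains the projection of $\supp\sigma$ to $M$, and a connected, relatively compact, smooth open domain $\Omega\supset K$. Choose $\zeta,\chi\in C_c^\infty(\Omega)$ with values in $[0,1]$ such that $\zeta=1$ near $K$ and $\chi=1$ near $\supp\zeta$. All these objects stay fixed. The construction below depends on a parameter $\delta\in(0,1)$, and $o(1)$ denotes quantities which tend to zero with $\delta$, uniformly in $t$.

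\medskip
\noindent{\bf The potential.} Let $s=\sigma+\delta$ and $G=s^{-4}$. Mollifying $\sigma$, we obtain a smooth function $\tilde s$ with $s/2\leq\tilde s\leq2s$, $|\nabla\tilde s|\leq2\e$, and $\tilde s=\delta$ outside $K$. Define
$$V=112\,\e^2\,\tilde s^{-2}.$$
Since $s\leq2$,
$$\Box G=-4s^{-5}\Box\sigma-20s^{-6}|\nabla\sigma|^2\geq-28\e^2s^{-2}G.$$
Therefore
\begin{equation}\label{potential}
(\Box+V)G\geq0,\qquad V\leq C\e^2G,\qquad\frac{|\nabla V|^2}V\leq C\e^4G.
\end{equation}

\medskip
\noindent{\bf The two solutions.} On $\Omega\times[0,T]$, with zero boundary values, solve
\begin{align*}
(\Box+V)h&=0,& h(\cdot,0)&=\eta^2,\\
(\Box^*+V)u&=0,& u(\cdot,T)&=\varphi^2+\kappa\chi,
\end{align*}
where $\kappa>0$ is chosen below. By the maximum principle $0\leq h\leq1$, $u\geq0$, and $u>0$ on $\supp\zeta\times[0,T]$. Thus $v=\V(u)$ is smooth there.

Write $u=u_1+\kappa u_2$, where $u_1$ and $u_2$ have final values $\varphi^2$ and $\chi$. We take $\kappa=\kappa(\delta)\leq\delta$ so small that $\kappa\|u_2\|_{C^2}\leq\delta$ and $\kappa\int G\chi\leq\delta$ at time $T$. Because $V\geq0$, the function $u_1$ is bounded independently of $\delta$.

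On $\Omega\setminus K$ the potential is the constant $112\e^2\delta^{-2}$, and the data of $h$ and $u_1$ vanish. By Lemma \ref{large}, both $h$ and $u$ are $o(1)$ in $C^2$ on a fixed neighborhood of $\supp\nabla\zeta$. For a positive function, $|\nabla u|^2/u$ is bounded in the interior by a multiple of the $C^2$ norm of $u$. Hence $v=o(1)$ on $\supp\nabla\zeta$ too. It follows that for $a\in\{h,|\nabla h|^2\}$ and $b\in\{u,v\}$
\begin{equation}\label{pairing}
\frac d{dt}\int\zeta ab=\int\zeta\bigl(b(\Box+V)a-a(\Box^*+V)b\bigr)+o(1),
\end{equation}
since the omitted term is $-\int(a\Delta\zeta+2\langle\nabla\zeta,\nabla a\rangle)b$.

\medskip
\noindent{\bf Claim 1:} For all $t$ we have $\int_\Omega u\leq1+o(1)$ and $\int_\Omega Gu\leq2$. Moreover, if $c_0$ and $\delta$ are small, the number $m=\int\eta^2u(\cdot,0)$ is at least $1/2$.

\medskip
Let $a\geq0$ be Lipschitz. The outward normal derivative of $u$ on $\partial\Omega$ is nonpositive, so
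$$\frac d{dt}\int_\Omega au\geq\int_\Omega u\,\partial_ta+\langle\nabla a,\nabla u\rangle+Vau,$$
with equality if $a$ vanishes on $\partial\Omega$. Taking $a=1$ and $a=G$, and using \eqref{potential}, we see that $\int u$ and $\int Gu$ are nondecreasing in $t$. At time $T$ both are at most $1+o(1)$, because $G\leq1$ on $D$. This proves the first two bounds.

Taking $a=\sigma$ now gives
$$\frac d{dt}\int\sigma u\leq\int(\e^2+V)u\leq C\e^2,$$
so that $\int\sigma u\geq1-C\e^2T$ at time $0$. Since $\eta^2\geq2\sigma(\cdot,0)-1$, we obtain $m\geq1-Cc_0-o(1)$. The claim follows.

\medskip
\noindent{\bf Claim 2:} The quantity
$$E(t)=\int\zeta\bigl(hv-\bar\tau|\nabla h|^2u\bigr)$$
satisfies $E(T)\geq E(0)-C\e^2\bar\tau-o(1)$.

\medskip
Use \eqref{pairing} and Lemma \ref{identity}, and integrate the divergence term by parts. As $\nabla V=0$ on $\supp\nabla\zeta$, we get
$$\frac d{dt}\int\zeta hv\geq\int\zeta\bigl(2\tau\langle\nabla h,\nabla V\rangle-hV\bigr)u-o(1).$$
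By \eqref{bochner},
$$(\Box+V)|\nabla h|^2\leq-V|\nabla h|^2-2h\langle\nabla h,\nabla V\rangle.$$
We use \eqref{pairing} again, together with $0\leq h\leq1$ and $\tau\leq\bar\tau$, to obtain
\begin{align*}
E'(t)&\geq\int\zeta\bigl(\bar\tau V|\nabla h|^2-4\bar\tau|\nabla h||\nabla V|-V\bigr)u-o(1)\\
&\geq-\int_\Omega\left(4\bar\tau\frac{|\nabla V|^2}V+V\right)u-o(1).
\end{align*}
By \eqref{potential} and Claim 1, the last integral is at most $C(\bar\tau\e^4+\e^2)\leq C\e^2$. Integration in time proves the claim.

\medskip
\noindent{\bf Conclusion.} At time $0$ we have $h=\eta^2$, so Lemma \ref{localize} and Claim 1 give
$$E(0)\geq m\mu_0-C\e^2\bar\tau-o(1).$$
At time $T$ we have $v=\V(\varphi^2+\kappa)$ on $\supp\zeta$. This converges in $L^1$ to $\V(\varphi^2)$ by dominated convergence, since $\nabla\varphi=0$ almost everywhere on $\{\varphi=0\}$. By \eqref{pairing} with $a=h$ and $b=u$, we also have $\int\zeta h\varphi^2=m+o(1)$ at time $T$. Hence \eqref{phi} gives
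$$E(T)\leq\int\zeta hv\leq m\mu_T+\beta+o(1).$$
By Claim 2, $m(\mu_0-\mu_T)\leq C\e^2\bar\tau+\beta+o(1)$, and $m\geq1/2$. Let $\delta\to0$ and then $\beta\to0$. \qed

\section{Second Step: Pseudolocality}\label{second}

\subsection{Main results}
In this section $g(t)$, $0\leq t\leq T$, is an arbitrary complete Ricci flow of dimension $n\geq2$.

\begin{thm}\label{pseudo}
For every $\alpha\in(0,1]$ there is $\delta=\delta(n,\alpha)\in(0,1)$ with the following property. If
\begin{equation}\label{almost}
\mu(B_0(x_0,r),g(0),\tau)\geq-\delta\quad\mbox{for all }0<\tau\leq r^2,
\end{equation}
then $|\Rm|\leq\alpha/t$ on $B_t(x_0,\delta r)$ for all $0<t\leq\min\{T,\delta^2r^2\}$.
\end{thm}

\begin{rmk}\label{iso}
Suppose that the domains in a ball $B$ satisfy the isoperimetric inequality with $1-\gamma$ times the Euclidean constant. Schwarz symmetrization, followed by the Euclidean logarithmic Sobolev inequality at scale $(1-\gamma)^2\tau$, gives
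$$\mu(B,g,\tau)\geq n\log(1-\gamma)+\tau\inf_BR.$$
So the hypotheses of \cite[Theorem 10.1]{perelman} imply \eqref{almost} on a smaller ball.
\end{rmk}

\begin{cor}\label{bounded}
For every $w>0$ there is $\delta_1=\delta_1(n,w)\in(0,1)$ such that if
$$|\Rm|(\cdot,0)\leq r^{-2}\mbox{ on }B_0(x_0,r)\quad\mbox{and}\quad\vol B_0(x_0,r)\geq wr^n,$$
then $|\Rm|\leq(\delta_1r)^{-2}$ on $B_t(x_0,\delta_1r)$ for all $0\leq t\leq\min\{T,\delta_1^2r^2\}$.
\end{cor}
\begin{proof}
By \cite{cgt}, the injectivity radius of $g(0)$ at $x_0$ is at least $c(n,w)r$. So if $\theta=\theta(n,w)$ is small, the exponential map identifies $B_0(x_0,\theta r)$ with a Euclidean ball, with bi-Lipschitz constant as close to $1$ as we wish. By Remark \ref{iso}, Theorem \ref{pseudo} applies at radius $\theta r$ with $\alpha=1$. Thus $|\Rm|\leq1/t$ on $B_t(x_0,r_1)$ for $t\leq r_1^2$, where $r_1=\delta\theta r$.

Now we use Chen's local estimate \cite[Theorem 3.1]{chen}. It says that if the balls $B_t(x_0,r_1)$ are relatively compact, $|\Rm|\leq1/t$ on them, and $|\Rm|(\cdot,0)\leq r_1^{-2}$ on $B_0(x_0,r_1)$, then $|\Rm|\leq C(n)(r_1-d_t(x_0,\cdot))^{-2}$ on these balls. The corollary follows.
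\end{proof}

\subsection{Proof of Theorem \ref{pseudo}}
The point selection and the rigidity argument are those of \cite[Section 10]{perelman}; compare also \cite{wangB}. We include them to make clear that bounded curvature is used only on the limit flow.

Suppose the theorem fails for a sequence $\delta_i\to0$. We mostly omit the index $i$. Rescale so that $\delta_ir_i=1$. By Lemma \ref{cutoff} i), there is a first time $T_1\in(0,1]$ at which $t|\Rm|\geq\alpha$ at some point $y$ of the closed ball of radius $1$ about $x_0$. Lemma \ref{cutoff} ii) therefore applies on $[0,T_1]$ with $A=r_i/3\to\infty$, and Theorem \ref{mono} gives
\begin{equation}\label{entropy}
\mu(B_t(x_0,A),g(t),\tau)\geq-\delta_i-32C_0A^{-2}\quad\mbox{for }0<t\leq T_1,\ 0<\tau\leq1.
\end{equation}

\medskip
\noindent{\bf Point selection.} Let $L=\sqrt A$ and write $d_t(x)=d_t(x_0,x)$. We claim that there is $(\bar x,\bar t)$ with
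$$0<\bar t\leq T_1,\qquad Q:=|\Rm|(\bar x,\bar t)\geq\alpha/\bar t,\qquad d_{\bar t}(\bar x)\leq1+2L\alpha^{-1/2},$$
such that
\begin{equation}\label{select}
|\Rm|(x,t)\leq4Q\quad\mbox{if }\ \bar t/2\leq t\leq\bar t\ \mbox{ and }\ d_t(x)\leq d_{\bar t}(\bar x)+LQ^{-1/2}.
\end{equation}
Start with $(y,T_1)$, and whenever \eqref{select} fails replace the current point by one which violates it. This preserves $t|\Rm|\geq\alpha$ and multiplies $Q$ by more than $4$. The total increase in distance is thus at most $2L\alpha^{-1/2}$. The points stay in a compact set by Lemma \ref{cutoff} i), so the process stops.

Let $B=B_{\bar t}(\bar x,LQ^{-1/2}/2)$ and $I=[\bar t-\alpha/(2Q),\bar t\,]\subseteq[\bar t/2,\bar t\,]$. Fix $x\in B$. As long as $t\in I$ and $d_t(x)\leq d_{\bar t}(\bar x)+(L-1)Q^{-1/2}$, the bound \eqref{select} holds on the balls of radius $Q^{-1/2}$ about $x_0$ and $x$. Then \cite[Lemma 8.3(b)]{perelman} gives $\partial_td_t(x)\geq-8nQ^{1/2}$. So $d_t(x)$ grows by at most $4nQ^{-1/2}$ as $t$ runs backwards through $I$. For large $L$ we conclude that $|\Rm|\leq4Q$ on $B\times I$, and that $B\subseteq B_t(x_0,A)$ for all $t\in I$.

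\medskip
\noindent{\bf The limit.} Consider the flows $Qg(\bar t+s/Q)$ on $B$, for $-\alpha/2\leq s\leq0$. Since $Q\geq\alpha$, the lower bound \eqref{entropy} holds for their entropies on $B$ at all scales $\tau\leq\alpha$. Together with the curvature bound, this bounds from below the volume of the unit ball about $\bar x$ \cite[Section 4]{perelman}.

By the local form of Hamilton's compactness theorem \cite[Appendix E]{kl}, a subsequence converges smoothly to a complete pointed flow $(M_\infty,g_\infty(s),x_\infty)$, $-\alpha/2<s\leq0$, with $|\Rm|\leq4$ and $|\Rm|(x_\infty,0)=1$. Compactly supported test functions can be transferred to the sequence, so
$$\mu(M_\infty,g_\infty(-a),a)\geq0,\qquad a=\alpha/4.$$

Let $u$ be the conjugate heat kernel of the limit based at $(x_\infty,0)$, and let $v=\V(u)$ with $\tau=-s$. The limit has bounded curvature, with bounded derivatives on $[-a,0]$. Hence $\int u=1$ and Perelman's Harnack inequality $v\leq0$ holds \cite{perelman,cty}. At time $-a$, apply Lemma \ref{localize} to functions $\eta$ which exhaust $M_\infty$ and have $\sup|\nabla\eta|\to0$. It shows that $v(\cdot,-a)\equiv0$. Since $\Box^*v\leq0$, the strong maximum principle gives $v\equiv0$ on $[-a,0)$. By Lemma \ref{identity},
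$$\Ric-\nabla^2\log u=\frac{g_\infty}{2|s|}.$$

The field $\nabla\log u$ has at most linear growth and so is complete. Thus $g_\infty(s)$ is isometric to $(|s|/a)g_\infty(-a)$. As the curvature stays bounded when $s\to0$, all these metrics are flat. This contradicts $|\Rm|(x_\infty,0)=1$. \qed

\section{Third Step: Necks}\label{third}

\subsection{Setup of Section \ref{third}}
Let $n\geq3$, let $\delta_1=\delta_1(n,\omega_n/2)$ be given by Corollary \ref{bounded}, and fix the constant in the definition of neck to be
\begin{equation}\label{A0}
A_0=15n/\delta_1.
\end{equation}

\subsection{Main result}
\begin{thm}\label{neck}
If $(M,g_0)$ contains a neck of scale $\lambda$, there is no complete Ricci flow on $M\times[0,\lambda^2]$ starting at $g_0$.
\end{thm}

\begin{rmk}
No curvature assumption is made on $g_0$ outside the $\lambda A_0$-neighborhood of $N$. If $M$ is closed, the theorem is a criterion for a finite time singularity.
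\end{rmk}

\begin{proof}
We may take $\lambda=1$. Suppose that such a flow exists. By (N2) and Corollary \ref{bounded},
$$|\Rm|\leq(15n)^{-2}\ \mbox{ on }B_t(y,1)\quad\mbox{for all }y\in\partial N,\ 0\leq t\leq1.$$
In particular
\begin{equation}\label{side}
R\geq-1/8\quad\mbox{on }\partial N\times[0,1].
\end{equation}
Moreover, Lemma \ref{cutoff} ii) with $A=A_0/3$ gives, for each $y\in\partial N$, a $\frac12$-cutoff $\sigma_y$ which vanishes outside $B_t(y,A_0)$ and has $\sigma_y(y,t)=1$. By Lemma \ref{cutoff} iii) there is also an $\e$-cutoff $\sigma$, with $\e=1/(2\ell)$, which equals $1$ on $N\times[0,1]$.

By Lemma \ref{cutoff} i), all these functions are supported in $\Omega\times[0,1]$ for a single relatively compact smooth domain $\Omega$. Let $\xi$ solve $\Box\xi=0$ on $\Omega\times[0,1]$, with $\xi=\xi_0$ on the parabolic boundary. Then $|\xi|\leq\ell$.

\medskip
\noindent{\bf Claim 1:} $|\nabla\xi|^2\leq2$ on $N\times[0,1]$.

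\medskip
From \eqref{bochner},
\begin{align*}
\Box(\sigma^2|\nabla\xi|^2)&\leq(2\e^2-2|\nabla\sigma|^2)|\nabla\xi|^2-2\sigma^2|\nabla^2\xi|^2+8\sigma|\nabla\sigma||\nabla\xi||\nabla^2\xi|\\
&\leq8\e^2|\nabla\xi|^2.
\end{align*}
Since $\Box\xi^2=-2|\nabla\xi|^2$, the function $\sigma^2|\nabla\xi|^2+4\e^2\xi^2$ is a weak subsolution of the heat equation. On the parabolic boundary it is at most $1+4\e^2\ell^2=2$, and the claim follows.

\medskip
\noindent{\bf Claim 2:} $\pm\xi\geq\ell/2$ on $\partial_\pm N\times[0,1]$.

\medskip
Let $y\in\partial_\pm N$. The function $2\ell(\sigma_y-t/4)$ is a weak subsolution. By (N2) it is at most $\ell\pm\xi$ on the parabolic boundary, and hence everywhere. Evaluating at $y$ proves the claim.

\medskip
\noindent{\bf Claim 3:} On $N\times[0,1)$ we have
$$R>Z:=\Psi-\frac{1+t}4,\qquad\mbox{where }\Psi=\frac{5n}{1-t+\xi^2}.$$

\medskip
The denominator $P=1-t+\xi^2$ satisfies $\Box P=-1-2|\nabla\xi|^2\geq-5$ by Claim 1. Thus
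$$\Box\Psi=5n\left(-\frac{\Box P}{P^2}-\frac{2|\nabla P|^2}{P^3}\right)\leq\frac{\Psi^2}n.$$
Because $\Psi^2\leq2Z^2+1/2$ and $n\geq3$, this gives
\begin{equation}\label{sub}
\Box Z\leq\frac2nZ^2+\frac1{2n}-\frac14<\frac2nZ^2.
\end{equation}

Wherever $|\xi|\geq\ell/2$ we have $\Psi\leq20/169<1/8$, and so $Z<-1/8$. At time $0$ we also have $Z<5n$ everywhere. Hence (N1), \eqref{side} and Claim 2 show that $R>Z$ on the parabolic boundary of $N\times[0,1)$. At a first interior point with $R=Z$ we would have $\Box(R-Z)\leq0$, which contradicts \eqref{bochner} and \eqref{sub}. This proves the claim.

\medskip
The domain $N$ is connected. So by Claim 2 there is, for every $t<1$, a point $x_t\in N$ with $\xi(x_t,t)=0$. Claim 3 gives
$$R(x_t,t)\geq\frac{5n}{1-t}-\frac12.$$
This is impossible, because $R$ is continuous on the compact set $N\times[0,1]$.
\end{proof}

\section{Main Theorems}\label{last}

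By Theorem \ref{neck}, a metric which contains necks of arbitrarily small scale is not the initial condition of any complete Ricci flow. To prove Theorems A and B we construct such metrics.

\begin{proof}[Proof of Theorem A]
{\bf The model.} Let $g_E$ be the Euclidean metric, $k=(n-2)/2$, and $s=\log|x|$. For $\beta>0$ consider on $\R^n\setminus\{0\}$ the metric
$$g_\beta=\tfrac1{100}(1+\beta\cosh ks)^{2/k}\bigl(ds^2+g_{S^{n-1}}\bigr)=\tfrac1{100}\,w^{4/(n-2)}g_E,$$
where
$$w=|x|^{-k}+\tfrac\beta2\bigl(1+|x|^{2-n}\bigr).$$
The Euclidean Laplacian of $w$ is $-k^2|x|^{-k-2}<0$, so $g_\beta$ has positive scalar curvature. As $\beta\to0$, the metric converges on compact sets to a cylinder with $R=100(n-1)(n-2)>5n$. Fix $\beta$ so that $R>5n$ on $\{|s|\leq20\ell\}$. Let $\xi_0$ be a smooth function of $s$ with values in $[-\ell,\ell]$, equal to $\pm\ell$ for $\pm s\geq20\ell$, and with $|d\xi_0/ds|<1/10$. Then $|\nabla\xi_0|<1$.

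The end $s\to\infty$ is asymptotically Euclidean, and $s\mapsto-s$ is an isometry. So for $S$ large, the balls of radius $2A_0$ centered on $\{|s|=S\}$ are as close to Euclidean balls as we wish, and they lie in $\{20\ell<|s|<S+1\}$. Then $N=\{|s|\leq S\}$ and $\xi_0$ form a neck of scale $1$, and they continue to do so after a small $C^2$ perturbation of the metric.

We change $w$ outside $\{|s|\leq S+1\}$ so that it is a positive constant near the origin and near infinity, and then dilate the coordinates. The result is a metric $\Theta g_E$ on $\R^n$ with the same neck, where $\Theta>0$ is smooth, depends only on $n$, and equals $1$ outside a Euclidean ball $B_\rho$. We take $\rho$ so large that $B_\rho$ contains the region corresponding to $\{|s|\leq S+1\}$.

\medskip
\noindent{\bf Grafting.} Let $(p_j)$ be a divergent sequence of distinct points of $M$. Choose $\lambda_j\to0$ so small that the charts $x\mapsto\exp_{p_j}(\lambda_jx)$, $x\in B_{2\rho}$, have disjoint images. Set $\hat g=\Theta(x)g$ in each chart and $\hat g=g$ elsewhere. This metric is smooth and uniformly equivalent to $g$, with a constant depending only on $n$. In particular it is complete.

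If $\lambda_j$ is small enough, then $\lambda_j^{-2}\hat g$ is as close as we wish to $\Theta g_E$ in $C^2(B_{2\rho})$. We extend $\xi_0$ by the constant $\ell$ outside the $j$-th chart, and conclude that $\hat g$ contains a neck of scale $\lambda_j$ for every $j$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $m=n-2\geq2$ and $\gamma=1/(100n)$. We can choose numbers
$$0<a_j<a_j+1<b_j<b_j+1<a_{j+1}$$
and a smooth function $F\geq0$ on $\R$, with $|F'|,|F''|\leq\gamma$, such that
$$F=0\ \mbox{ on }(-\infty,0]\mbox{ and on each }[a_j,a_j+1],\qquad F=j\ \mbox{ on }[b_j,b_j+1].$$
In polar coordinates on $\R^2$ define
$$g=dr^2+p(r)^2d\theta^2+q(r)^2g_{S^m},\qquad p=r(1+r^2)^{-1/4},\quad q=e^{-F(\log r)}.$$
The function $p$ is borrowed from Wei \cite{wei}. The metric is smooth and complete. The eigenvalues of its Ricci tensor are
$$-\frac{p''}p-m\frac{q''}q,\qquad-\frac{p''}p-m\frac{p'q'}{pq},\qquad(m-1)\frac{1-q'^2}{q^2}-\frac{q''}q-\frac{p'q'}{pq},$$
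and
$$-\frac{p''}p=\frac{6+r^2}{4(1+r^2)^2}>0.$$
For $r\leq1$ we have $q=1$, and the eigenvalues are positive. For $r\geq1$ we have $q\leq1$ and
$$-\frac{p''}p\geq\frac1{8r^2},\qquad0<\frac{p'}p\leq\frac1r,\qquad\left|\frac{q'}q\right|\leq\frac\gamma r,\qquad\left|\frac{q''}q\right|\leq\frac{3\gamma}{r^2},$$
so they are positive as well. Hence $\Ric>0$.

Let $r_j=e^{a_j+1/2}$ and $N_j=\{r_j\leq r\leq r_{j+1}\}$. With base points on $\partial N_j$, the metric $g$ converges smoothly as $j\to\infty$ to the product of the flat plane with the unit sphere $S^m$. Fix any $\lambda>0$ so small that this product, multiplied by $\lambda^{-2}$, satisfies the curvature and volume bounds in (N2) strictly.

The band $\{b_j\leq\log r\leq b_j+1\}\subset N_j$ has $R\geq e^{2j}$. Its width and its distance to $\partial N_j$ tend to infinity. For large $j$ we can therefore let $\xi_0=\xi_0(r)$ increase from $-\ell$ to $\ell$ within this band, with $|d\xi_0/dr|\leq1/\lambda$. This makes $N_j$ a neck of scale $\lambda$, and $\lambda$ is arbitrarily small.
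\end{proof}

\begin{rmk}
Extend $q$ by $1$ for $r\leq0$. The metric $dr^2+q^2g_{S^{n-1}}$ on $\R\times S^{n-1}$, $n\geq3$, has $R>0$, and the same argument finds necks of arbitrarily small scale in it. This confirms the expected behavior for a metric of the kind described in the Introduction.
\end{rmk}

\begin{proof}[Proof of Theorem C]
Let $g(t)$ and $\bar g(t)$ be complete flows on $[0,T]$ starting at $g_0$, where $\bar g$ has bounded curvature. The metrics $\bar g(t)$ are uniformly equivalent to $g_0$. So there are $r,w>0$ such that every $\bar g(t)$ satisfies the hypotheses of Corollary \ref{bounded} at every point.

Suppose $g(t_0)=\bar g(t_0)$ for some $t_0<T$. By the corollary, $g$ has bounded curvature on $M\times[t_0,t_1]$, where $t_1=\min\{T,t_0+\delta_1^2r^2\}$. By \cite{chenzhu}, two complete flows with bounded curvature and the same initial metric coincide, so $g=\bar g$ on $[t_0,t_1]$. Starting from $t_0=0$, we reach $T$ in finitely many steps.
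\end{proof}

\section{Appendix}

\subsection{Cutoffs from the distance function}
\begin{proof}[Proof of Lemma \ref{cutoff}]
Fix $t_0$. The closure of $B_{t_0}(x_0,2A)$ is compact, and on it $g(t)\to g(t_0)$ uniformly as $t\to t_0$. So this ball contains $\{d_t(x_0,\cdot)\leq A\}$ for all $t$ near $t_0$. It follows that $d=d_t(x_0,x)$ is locally Lipschitz on $M\times[0,T]$, and that i) holds.

Perelman \cite[Lemma 8.3(a)]{perelman} showed that if $\Ric\leq(n-1)\kappa$ on $B_t(x_0,r_0)$, then
$$\Box d\geq-(n-1)\left(\tfrac23\kappa r_0+r_0^{-1}\right)\quad\mbox{where }d>r_0.$$
The proof uses only the second variation formula along a minimizing geodesic. The inequality holds pointwise off the cut locus. It therefore holds weakly, because the singular part of $\Delta d$ is nonpositive.

Fix a smooth nonincreasing function $\phi$ with $\phi=1$ on $(-\infty,2]$, $\phi=0$ on $[3,\infty)$, $|\phi'|\leq4$ and $|\phi''|\leq16$. For ii), take $r_0=\sqrt t$ and $\kappa=1/t$. Then $\Box(d+4n\sqrt t)\geq0$ where $d>\sqrt t$, and
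$$\sigma=\phi\bigl((d+4n\sqrt t)/A\bigr)$$
has the required support and satisfies both inequalities with $\e=4/A$.

This function is Lipschitz in time only away from $t=0$, but that is easily corrected. The curvature is bounded on $\{d\leq1\}$, so $\Box d\geq-C_1$ where $d>A$, for some constant $C_1$. Hence we may replace $4n\sqrt t$ by the smaller Lipschitz function $\int_0^t\min\{2n/\sqrt{t'},C_1\}\,dt'$.

For iii), take $C_1$ such that $\Box d\geq-C_1$ where $d>1$, and use $\phi((d+C_1t)/A)$ with $A$ large.
\end{proof}

\subsection{Large potentials}
\begin{lemm}\label{large}
Fix a smooth family of metrics and a smooth function $c$ on $O\times[0,T]$, where $O$ is an open manifold. Let $w_\Lambda$ be uniformly bounded smooth solutions of
$$(\partial_t-\Delta+c+\Lambda)w_\Lambda=0,\qquad w_\Lambda(\cdot,0)=0.$$
Then $w_\Lambda\to0$ smoothly on compact subsets of $O\times[0,T]$ as $\Lambda\to\infty$.
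\end{lemm}
\begin{proof}
Let $0\leq\vartheta\in C_c^\infty(O)$ equal $1$ near a given compact set, and let $b=\exp(-\Lambda^{1/3}\vartheta)$. Since $|\Delta b|\leq C\Lambda^{2/3}b$, for large $\Lambda$ the function $b$ is a supersolution on a fixed compact neighborhood of $\supp\vartheta$. The maximum principle gives $|w_\Lambda|\leq Ce^{-\Lambda^{1/3}}$ where $\vartheta=1$. In the interior parabolic estimates each derivative costs only a power of $\Lambda$, and the lemma follows.
\end{proof}

\subsection{Almost minimizers of the entropy}
For a smooth function $\varphi$, which may vanish, we interpret $\V(\varphi^2)$ as
$$\tau(-4\varphi\Delta\varphi+R\varphi^2)-\varphi^2\log\varphi^2-c_\tau\varphi^2.$$
This agrees with the earlier definition where $\varphi\neq0$.

\begin{lemm}\label{test}
Let $D$ be nonempty, open, connected and relatively compact, and let $\beta>0$. There is $\varphi\in C_c^\infty(D)$ with $\int\varphi^2=1$ and
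$$\int|\V(\varphi^2)-\mu(D,g,\tau)\varphi^2|\leq\beta.$$
\end{lemm}
\begin{proof}
The entropy of $D$ is the limit of the entropies of an exhaustion by smooth connected domains, so we may assume that $\partial D$ is smooth. By Rothaus \cite{rothaus} and elliptic regularity, the infimum is attained by a function $\psi\in C^2(\overline D)$ which is smooth and positive in $D$ and vanishes on $\partial D$. Its Euler--Lagrange equation says that $\V(\psi^2)=\mu(D,g,\tau)\psi^2$.

Let $H$ be a smooth function with $H(x)=0$ for $x\leq1$ and $H(x)=x$ for $x\geq2$. The functions $\psi_j=j^{-1}H(j\psi)$ belong to $C_c^\infty(D)$ and equal $\psi$ on $\{\psi\geq2/j\}$. The products $\psi_j\Delta\psi_j$ are uniformly bounded. Hence $\V(\psi_j^2)\to\V(\psi^2)$ in $L^1$, and we take $\varphi=\psi_j/\|\psi_j\|_{L^2}$ with $j$ large.
\end{proof}

\end{document}
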